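\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\fppf}{\mathrm{fppf}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Res}{Res}

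\begin{document}

\title{Lifting Brauer classes from characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\Br(R)[p^n]\to\Br(R/I)[p^n]$ is surjective for every commutative ring $R$ and every ideal $I$ which contains $p$ and lies in the Jacobson radical. No root of unity is required, and $p=2$ is allowed, although cyclic extensions of degree $8$ do not lift. The same holds for the syntomic cohomology $H^{q+1}(-,\Z/p^n(q))$ with $q\geq 1$, and it fails for Brauer classes of order prime to $p$. We also answer the lifting question of Auslander and Goldman for all semilocal rings whose residue fields have positive characteristic.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

By a theorem of G.~Azumaya \cite{Az}, a henselian local ring has the same Brauer group as its residue field, and R.~Strano \cite{St} extended this to henselian pairs. Without the henselian hypothesis injectivity is lost at once, but surjectivity is a subtle matter. The question whether $\Br(R)\to\Br(k)$ is surjective for every local ring $R$ with residue field $k$ goes back to M.~Auslander and O.~Goldman \cite{AG}. The universal examples are local rings of affine spaces over $\Z$, so that the question is a stable form of the rationality problem for the centers of generic division algebras (cf.~\cite{Sa84}).

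In residue characteristic $p$, the $p$-primary part of the question makes sense for rings which are far from local. Call $(R,I)$ a {\it Zariski pair} if $R$ is a commutative ring and $I$ is an ideal contained in its Jacobson radical. The problem, studied by D.~Saltman in \cite{SaMixed}, is whether a Brauer class of exponent $p^n$ over an $\F_p$-algebra $R/I$ lifts to a class of the same exponent over $R$, which may well have characteristic $0$. Our purpose is to solve this problem for all $p$, $n$, and $(R,I)$.

The earlier results known to us proceed by lifting the data by which an algebra is presented. For a local $\Z[1/m,\zeta_m]$-algebra, surjectivity on $m$-torsion follows from the theorem of A.~Merkurjev and A.~Suslin \cite{MS}. For an $\F_p$-algebra, M.-A.~Knus, M.~Ojanguren, and Saltman \cite{KOS} showed that the $p$-torsion of the Brauer group is generated by algebras with a relation $xy-yx=1$, and these lift along any surjection of $\F_p$-algebras. Cyclic algebras can be lifted whenever cyclic extensions can, and the latter question was studied by Saltman in \cite{Sa82}. The work closest to ours is \cite{SaMixed}. There Artin--Schreier extensions and the relation $xy-yx=1$ are deformed to mixed characteristic by means of a $p$th root of unity, and lifting theorems for exponent $p$ are deduced. Exponent $p^n$ and rings without roots of unity are also treated there, with the prime $2$ as an exception. This exception is unavoidable for any method that lifts cyclic extensions: by S.~Wang's counterexample to Grunwald's theorem \cite{Wa}, the extension $\F_{2^8}/\F_2$ has no cyclic lift to $\Z_{(2)}$.

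We show that the Brauer group itself has no exceptional case.

\begin{theorem}[Corollary \ref{cor:Brauer}]\label{thm:intro1}
Let $p$ be a prime, and let $(R,I)$ be a Zariski pair such that $p$ is nilpotent in $R/I$. Then $\Br(R)[p^n]\to\Br(R/I)[p^n]$ is surjective for every $n\geq 1$.
\end{theorem}

For the cases covered by \cite{SaMixed}, only the proof is new. The restriction to $p$-primary classes is necessary: for every prime $\ell\neq p$, there is a Zariski pair of $\F_p$-algebras with an $\ell$-torsion class which does not lift (Proposition \ref{prop:counter}).

Theorem \ref{thm:intro1} comes from the weight one case of a result on the syntomic complexes $\Z/p^n(q)$ of \cite{BMS} and \cite{BL}.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:intro2}
Let $(R,I)$ be a Zariski pair with $p\in I$. Then, for all $n\geq 1$ and $q\geq 1$, the following map is surjective.
$$H^{q+1}(R,\Z/p^n(q))\longrightarrow H^{q+1}(R/I,\Z/p^n(q))$$
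\end{theorem}

For a henselian pair, this map is bijective by the rigidity theorem of B.~Antieau, A.~Mathew, M.~Morrow, and T.~Nikolaus \cite[Theorem 5.2]{AMMN}. Wang's counterexample says that Theorem \ref{thm:intro2} is false for $q=0$.

For semilocal rings we can also handle torsion prime to the residue characteristics, including $2$-primary torsion of any order.

\begin{theorem}[Theorem \ref{thm:semilocal}]\label{thm:intro3}
Let $R$ be a semilocal ring whose residue fields $k_1,\ldots,k_r$ have positive characteristic. Then $\Br(R)[m]\to\prod_i\Br(k_i)[m]$ is surjective for every $m\geq 1$.
\end{theorem}

We do not settle the question of Auslander and Goldman for a general residue field $k$ of characteristic $0$. There we prove only a criterion: a class lifts to all local rings with residue field $k$ exactly when it is a sum of corestrictions of cyclic algebras (Proposition \ref{prop:criterion}).

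Let us explain the method in a simple case where Wang's obstruction is present. Put $R=\Z[t]_{(2)}$, whose residue field is $\F_2(t)$, and consider the cyclic algebra $(\chi,t)$, where $\chi$ is a character of order $8$ of the absolute Galois group of $\F_2$. The character $\chi$ does not lift to $R$ (Example \ref{ex:Wang}). However, $\F_{2^8}$ does lift as an \'etale algebra, that is, as a torsor under the symmetric group $\mathfrak{S}_8$. Divide this torsor by the group generated by an $8$-cycle. We obtain a finite \'etale $R$-algebra $S$ and a character $\widetilde\chi\in H^1_{\et}(S,\Z/8)$. The algebra $S/2S$ has a factor $\F_2(t)$ on which $\widetilde\chi$ is $\chi$. We have no control of $\widetilde\chi$ on the other factors, and this is why its corestriction does not lift $\chi$. A cyclic algebra, however, has a second entry. Choose $b\in S^\times$ which reduces to $t$ on the distinguished factor and to $1$ on the others. Then $\cores_{S/R}(\widetilde\chi,b)$ lifts $(\chi,t)$.

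For the general case we prove that, over an arbitrary $\F_p$-algebra, every class becomes a sum of cyclic classes on a finite \'etale cover which has degree prime to $p$ and which lifts. Several devices here are classical. The passage to the symmetric group is standard in the theory of generic extensions \cite{Sa82}. A function equal to $1$ on unwanted sheets is familiar from the theory of presheaves with transfers \cite{Vo00}. The cover just mentioned is built from S.~Abhyankar's \'etale cover of the affine line by $\Gm$ \cite{Ab}. For Theorem \ref{thm:intro3} we also use coflasque resolutions, which J.-L.~Colliot-Th\'el\`ene and J.-J.~Sansuc applied to lifting problems in degree one \cite{CTS87}.

Here is the plan of the paper. We fix the coefficients and recall corestriction in \S\ref{sec:coeff}. In \S\ref{sec:etale} we extend torsors to finite \'etale covers, and in \S\ref{sec:cyclic} we use this to lift cyclic classes. The generation by cyclic classes in characteristic $p$ is proved in \S\ref{sec:charp}, and Theorems \ref{thm:intro1} and \ref{thm:intro2} follow in \S\ref{sec:Zariski}. Semilocal rings are the subject of \S\ref{sec:semilocal}. The final section \S\ref{sec:counter} contains the counterexample for torsion prime to $p$.

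\section{Coefficients and corestriction}\label{sec:coeff}
All rings are commutative. We write $\Br(R)$ for the group of classes of Azumaya $R$-algebras. It is the torsion subgroup of $H^2_{\et}(R,\Gm)$ by O.~Gabber's theorem \cite{Ga}. Hence the Kummer sequence gives a functorial surjection
\begin{equation}\label{eq:Kummer}
H^2_{\fppf}(R,\mu_m)\longrightarrow\Br(R)[m],
\end{equation}
which is bijective if $R$ is semilocal. We write $(b)\in H^1_{\fppf}(R,\mu_m)$ for the Kummer class of $b\in R^\times$.

We need the following properties of the syntomic complexes $\Z/p^n(q)(R)$, which are defined for all rings $R$ in \cite[\S8.4]{BL}.

\begin{theorem}[{\cite[\S7.4, \S8.4]{BL}, \cite[Theorem 5.1]{AMMN}, \cite[\S8]{BMS}}]\label{thm:syn}
Let $p$ be a prime, and let $n,q\geq 1$.\par
(1) The functor $\Z/p^n(q)$ is an \'etale sheaf with values in the derived $\infty$-category of $\Z/p^n$-modules. There are products $\Z/p^n(q)\otimes\Z/p^n(q')\to\Z/p^n(q+q')$, and $\Z/p^n(q)\otimes^L_{\Z/p^n}\Z/p\cong\Z/p(q)$.\par
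(2) We have $\Z/p^n(1)(R)\cong R\Gamma_{\fppf}(R,\mu_{p^n})$. If $p\in R^\times$, then $\Z/p^n(q)(R)\cong R\Gamma_{\et}(R,\mu_{p^n}^{\otimes q})$, compatibly with products.\par
(3) The restriction of $\Z/p^n(q)$ to $\F_p$-algebras is left Kan extended from finitely generated polynomial $\F_p$-algebras.\par
(4) For a smooth $\F_p$-algebra $A$, we have $\Z/p^n(q)(A)\cong R\Gamma_{\et}(A,W_n\Omega^q_{\log})[-q]$, compatibly with products. The class $(b)$ corresponds to $d\log[b]$ up to sign.
\end{theorem}

\begin{remark}
The results on Brauer groups use only $q=1$. In this case one may take the first formula in (2) as a definition, and (4) is classical. The property (3) is used only in Lemma \ref{lem:poly}, for which we also give a direct proof when $q=1$.
\end{remark}

For a positive integer $m=\prod_pp^{n_p}$ and $q\geq1$, put $\Z/m(q)=\bigoplus_{p\mid m}\Z/p^{n_p}(q)$ and
$$H^{q+1}_m(R)=H^{q+1}(R,\Z/m(q)).$$
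Thus $H^2_m(R)=H^2_{\fppf}(R,\mu_m)$. The image of a class $\alpha$ under a homomorphism $R\to R'$ is denoted by $\alpha_{R'}$.

\begin{definition}\label{def:cyclic}
For $\chi\in H^1_{\et}(R,\Z/m)$ and $b_1,\ldots,b_q\in R^\times$, we put
$$(\chi,b_1,\ldots,b_q)=\chi\cup(b_1)\cup\cdots\cup(b_q)\in H^{q+1}_m(R),$$
and call it a {\it cyclic class}. It vanishes if $b_1=1$. For $q=1$, its image under \eqref{eq:Kummer} is, up to sign, the class of the cyclic algebra defined by $\chi$ and $b_1$.
\end{definition}

Let $S$ be a finite \'etale $R$-algebra. Consider the free sheaves of $\Z/m$-modules on $\Spec R$ and on $\Spec S$ over the big \'etale site. Sending a point to the sum of its preimages defines a morphism from the first to the second. By Theorem \ref{thm:syn} (1), it induces the {\it corestriction}
$$\cores_{S/R}\colon H^{q+1}_m(S)\longrightarrow H^{q+1}_m(R),$$
and similarly for $H^1_{\et}(-,\Z/m)$. The following formulae hold already for the morphisms of free sheaves, as one checks \'etale locally, where $S$ is split.
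\begin{align}
(\cores_{S/R}\alpha)_{R'}&=\cores_{S\otimes_RR'/R'}(\alpha_{S\otimes_RR'})&&\text{for any }R\to R',\label{eq:bc}\\
\cores_{S_1\times S_2/R}(\alpha_1,\alpha_2)&=\cores_{S_1/R}\alpha_1+\cores_{S_2/R}\alpha_2,\label{eq:add}\\
\cores_{S/R}(\alpha_S)&=d\alpha&&\text{if $S$ has rank $d$}.\label{eq:deg}
\end{align}

\section{Finite \'etale algebras over Zariski pairs}\label{sec:etale}
Let $(R,I)$ be a Zariski pair. If $S$ is a finite $R$-algebra, then every maximal ideal of $S$ lies over a maximal ideal of $R$. Hence $(S,IS)$ is a Zariski pair. In particular, every lift of a unit of $S/IS$ is a unit of $S$.

\begin{definition}
(1) A finite \'etale $R/I$-algebra is {\it weakly liftable} if it is isomorphic to a direct factor of $S/IS$ for some finite \'etale $R$-algebra $S$. We apply the same term to a torsor over $\Spec(R/I)$ under a finite group if its coordinate ring is weakly liftable. No lift of the group action is required.\par
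(2) An algebra $A'$ over a ring $A$ is {\it elementary} if there is a tower $A=A_0\to\cdots\to A_s=A'$ with $A_{i+1}=A_i[X]/(f_i)$, where $f_i$ is monic of positive degree and its discriminant is a unit of $A_i$. Such an algebra is finite \'etale and free.
\end{definition}

\begin{proposition}\label{prop:torsor}
Let $G$ be a finite group, and let $Y$ be a weakly liftable $G$-torsor over $\Spec(R/I)$. Then there exist a finite \'etale $R$-algebra $S$, a $G$-torsor $\widetilde Y$ over $\Spec S$, and an isomorphism of $R/I$-algebras $S/IS\cong R/I\times A'$ such that the restriction of $\widetilde Y$ to the first factor is isomorphic to $Y$.
\end{proposition}

The next two lemmas supply weakly liftable torsors.

\begin{lemma}\label{lem:elementary}
(1) Every elementary $R/I$-algebra is isomorphic to $S/IS$ for an elementary $R$-algebra $S$.\par
(2) If $p\in I$, then every $\Z/p^n$-torsor over $\Spec(R/I)$ is weakly liftable.
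\end{lemma}

\begin{proof}
(1) Suppose that $A_i=S_i/IS_i$ with $S_i$ elementary over $R$. Lift $f_i$ to a monic polynomial $\widetilde f_i\in S_i[X]$. Its discriminant lifts a unit, and is therefore a unit. Put $S_{i+1}=S_i[X]/(\widetilde f_i)$, and continue.\par
(2) A $\Z/p^n$-torsor is a tower of $n$ torsors under $\Z/p$. By Artin--Schreier theory, a $\Z/p$-torsor over an affine $\F_p$-scheme is given by an equation $X^p-X=a$. Hence the coordinate ring is elementary, and (1) applies.
\end{proof}

\begin{lemma}\label{lem:semilocal}
If $R$ is semilocal and $I$ is its Jacobson radical, then every finite \'etale $R/I$-algebra is weakly liftable.
\end{lemma}

\begin{proof}
Write $R/I=k_1\times\cdots\times k_r$. A finite product of weakly liftable algebras is weakly liftable. So it suffices to treat a finite separable field extension $k_1[X]/(f_1)$ of $k_1$, with $f_1$ monic of degree $d$. Over every field there is a monic separable polynomial of degree $d$; take an irreducible one if the field is finite, and a split one otherwise. Choose such an $f_i\in k_i[X]$ for $i\geq2$. Then $\prod_ik_i[X]/(f_i)$ is elementary over $R/I$, and we conclude by Lemma \ref{lem:elementary} (1).
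\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:torsor}]
Choose a finite \'etale $R$-scheme $Z$ and an open and closed immersion $\iota\colon Y\to Z\otimes_RR/I$. In the product $\prod_{g\in G}Z$ over $R$, let $\widetilde Y$ be the complement of all the diagonals $z_g=z_{g'}$ $(g\neq g')$. These diagonals are open and closed, so $\widetilde Y$ is finite \'etale over $R$. Let $G$ act on $\widetilde Y$ by $(hz)_g=z_{gh}$. The action is free because the coordinates of $z$ are pairwise distinct. Hence $\widetilde Y/G=\Spec S$ is finite \'etale over $R$, and $\widetilde Y$ is a $G$-torsor over it.

Since $G$ acts freely on $Y$ and $\iota$ is a monomorphism, the formula $y\mapsto(\iota(gy))_{g\in G}$ defines a morphism $Y\to\widetilde Y\otimes_RR/I$. It is $G$-equivariant. On quotients it gives a section
$$s\colon\Spec(R/I)\longrightarrow\Spec(S/IS),$$
together with a morphism of torsors $Y\to s^*\widetilde Y$, which is necessarily an isomorphism. A section of a finite \'etale morphism is an open and closed immersion. This gives the decomposition of $S/IS$.
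\end{proof}

\section{Lifting of cyclic classes}\label{sec:cyclic}

\begin{theorem}\label{thm:cyclic}
Let $(R,I)$ be a Zariski pair, and let $m,q\geq1$. Let $\chi\in H^1_{\et}(R/I,\Z/m)$ be the class of a weakly liftable torsor, and let $b_1,\ldots,b_q\in(R/I)^\times$. Then $(\chi,b_1,\ldots,b_q)$ lies in the image of $H^{q+1}_m(R)\to H^{q+1}_m(R/I)$.
\end{theorem}

\begin{proof}
Proposition \ref{prop:torsor} gives a finite \'etale $R$-algebra $S$, a decomposition $S/IS\cong R/I\times A'$, and $\widetilde\chi\in H^1_{\et}(S,\Z/m)$ whose restriction to the first factor is $\chi$. For each $j$, choose a lift $\widetilde b_j\in S$ of the unit $(b_j,1)\in R/I\times A'$. It is a unit of $S$. Put
$$\widetilde\alpha=\cores_{S/R}(\widetilde\chi,\widetilde b_1,\ldots,\widetilde b_q)\in H^{q+1}_m(R).$$
By \eqref{eq:bc} and \eqref{eq:add}, we have
$$\widetilde\alpha_{R/I}=(\chi,b_1,\ldots,b_q)+\cores_{A'/(R/I)}(\widetilde\chi_{A'},1,\ldots,1).$$
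The last term vanishes because $q\geq1$.
\end{proof}

\begin{example}\label{ex:Wang}
In Theorem \ref{thm:cyclic}, the class $\chi$ itself need not lift. Let $R=\Z[t]_{(2)}$ and $I=2R$, and let $\chi$ be a generator of $H^1_{\et}(\F_2,\Z/8)$. Suppose that $\chi_{\F_2(t)}$ lifts to $R$. Then there are $g\in\Z_{(2)}[t]$, nonzero modulo $2$, and $\widetilde\chi\in H^1_{\et}(\Z_{(2)}[t,1/g],\Z/8)$ whose reduction modulo $2$ is the pullback of $\chi$. Choose a monic $f\in\Z[t]$ of odd degree $d$ whose reduction is irreducible and does not divide that of $g$. The ring $O=\Z_{(2)}[t]/(f)$ is finite \'etale over $\Z_{(2)}$, and $g$ is a unit in it. By \eqref{eq:bc} and \eqref{eq:deg}, the class $\cores_{O/\Z_{(2)}}(\widetilde\chi_O)$ reduces to $d\chi$, which has order $8$. It thus defines a cyclic extension of $\Q$ of degree $8$ in which $2$ is inert. There is no such extension \cite{Wa}.
\end{example}

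\section{Cyclic classes in characteristic $p$}\label{sec:charp}
In this section we fix a prime $p$ and integers $n,q\geq1$.

\begin{proposition}\label{prop:generation}
Let $A$ be an $\F_p$-algebra, and let $\alpha\in H^{q+1}_{p^n}(A)$. Then there is an elementary $A$-algebra $A'$, whose rank is a power of $p+1$, such that $\alpha_{A'}$ is a sum of cyclic classes. Consequently $\alpha=\cores_{A'/A}\gamma$ for a sum $\gamma$ of cyclic classes over $A'$.
\end{proposition}

We repeatedly use the following vanishing, where $A$ is an $\F_p$-algebra and $\mathcal F$ is an \'etale sheaf on $\Spec A$ killed by a power of $p$ (\cite[X, Th\'eor\`eme 5.1]{SGA4} and passage to the limit).
\begin{equation}\label{eq:cd}
H^i_{\et}(A,\mathcal F)=0\qquad(i\geq2)
\end{equation}
By Theorem \ref{thm:syn} (4), it implies that $\Z/p^n(q)(A)$ has no cohomology in degrees $>q+1$ when $A$ is smooth over $\F_p$.

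\begin{lemma}\label{lem:poly}
For $A$ and $\alpha$ as in Proposition \ref{prop:generation}, there is a homomorphism $P=\F_p[x_1,\ldots,x_N]\to A$ such that $\alpha$ lies in the image of $H^{q+1}_{p^n}(P)$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:syn} (3), $\Z/p^n(q)(A)$ is the colimit of the complexes $\Z/p^n(q)(P)$ over all homomorphisms $P\to A$ from finitely generated polynomial algebras. These complexes have no cohomology in degrees $>q+1$, and $H^{q+1}$ commutes with colimits of such complexes. Hence $\alpha$ is a finite sum of classes coming from polynomial algebras $P_1,\ldots,P_s$. Take $P=P_1\otimes\cdots\otimes P_s$.

Here is a direct proof for $q=1$. By passage to the limit we may assume that $A$ is a quotient of some $P$; let $i\colon\Spec A\to\Spec P$ be the closed immersion. Let $\epsilon$ be the projection from the fppf site to the \'etale site. The Kummer sequence gives $R^1\epsilon_*\mu_{p^n}=\Gm/p^n$ and $R^j\epsilon_*\mu_{p^n}=0$ for $j\geq2$. By \eqref{eq:cd}, we get $H^2_{p^n}(A)=H^1_{\et}(A,\Gm/p^n)$, and likewise for $P$. The morphism of \'etale sheaves $\Gm/p^n\to i_*(\Gm/p^n)$ is surjective, and its kernel has no $H^2$ by \eqref{eq:cd}. Hence $H^2_{p^n}(P)\to H^2_{p^n}(A)$ is surjective.
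\end{proof}

\begin{lemma}\label{lem:torus}
For $T=\F_p[t_1^{\pm1},\ldots,t_N^{\pm1}]$, the group $H^{q+1}_{p^n}(T)$ is generated by the cyclic classes $(\chi,t_{i_1},\ldots,t_{i_q})$ with $\chi\in H^1_{\et}(T,\Z/p^n)$.
\end{lemma}

\begin{proof}
First assume $n=1$. We have an exact sequence of \'etale sheaves (\cite[0, \S2.4]{Il})
\begin{equation}\label{eq:Cartier}
0\longrightarrow\Omega^q_{\log}\longrightarrow\Omega^q\xrightarrow{\;C^{-1}-1\;}\Omega^q/d\Omega^{q-1}\longrightarrow0.
\end{equation}
The differential $d$ is a linear map of quasi-coherent modules after Frobenius pushforward, and $\Spec T$ is affine. So the boundary map induces a surjection
$$\Omega^q_T\longrightarrow H^1_{\et}(T,\Omega^q_{\log})=H^{q+1}_p(T).$$
The $T$-module $\Omega^q_T$ is generated by the forms $\omega=d\log t_{i_1}\wedge\cdots\wedge d\log t_{i_q}$. Since $C^{-1}(a\omega)=a^p\omega$, multiplication by $\omega$ maps the Artin--Schreier sequence to \eqref{eq:Cartier}. Hence the image of $a\omega$ is $\pm(\chi_a,t_{i_1},\ldots,t_{i_q})$, where $\chi_a$ is the Artin--Schreier class of $a$. This proves the case $n=1$.

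For general $n$, the complex $\Z/p^n(q)(T)$ has no cohomology above degree $q+1$. Therefore Theorem \ref{thm:syn} (1) gives $H^{q+1}_{p^n}(T)/p\cong H^{q+1}_p(T)$. The map $H^1_{\et}(T,\Z/p^n)\to H^1_{\et}(T,\Z/p)$ is surjective by \eqref{eq:cd}. Thus the classes in the statement generate $H^{q+1}_{p^n}(T)$ modulo $p$. As this group is killed by $p^n$, they generate it.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:generation}]
Choose $P\to A$ as in Lemma \ref{lem:poly}, and a class $\alpha_0\in H^{q+1}_{p^n}(P)$ mapping to $\alpha$. Put
$$T=P[t_1,\ldots,t_N]/(t_i^{p+1}-x_it_i+1;\ 1\leq i\leq N).$$
The equations say that $t_i$ is invertible and $x_i=t_i^p+t_i^{-1}$. Hence $T$ is the Laurent polynomial ring of Lemma \ref{lem:torus}. The derivative of the $i$th equation with respect to $t_i$ is $t_i^p-x_i=-t_i^{-1}$, which is a unit. Thus $T$ is an elementary $P$-algebra of rank $(p+1)^N$.

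Put $A'=A\otimes_PT$. By Lemma \ref{lem:torus}, $(\alpha_0)_T$ is a sum of cyclic classes, and so is its image $\alpha_{A'}$. Choose a positive integer $c$ with $c(p+1)^N\equiv1\bmod p^n$. Then $\gamma=c\,\alpha_{A'}$ satisfies $\cores_{A'/A}\gamma=\alpha$ by \eqref{eq:deg}.
\end{proof}

\section{The lifting theorem: Zariski pairs}\label{sec:Zariski}

\begin{theorem}\label{thm:main}
Let $p$ be a prime, and let $(R,I)$ be a Zariski pair with $p\in I$. Then $H^{q+1}_{p^n}(R)\to H^{q+1}_{p^n}(R/I)$ is surjective for all $n,q\geq1$.
\end{theorem}

\begin{proof}
Put $A=R/I$, and let $\alpha\in H^{q+1}_{p^n}(A)$. Write $\alpha=\cores_{A'/A}\gamma$ as in Proposition \ref{prop:generation}. By Lemma \ref{lem:elementary} (1), we have $A'=R'/IR'$ for a finite \'etale $R$-algebra $R'$. The pair $(R',IR')$ is a Zariski pair with $p\in IR'$. By Lemma \ref{lem:elementary} (2) and Theorem \ref{thm:cyclic}, every cyclic class over $A'$ lifts to $R'$. Hence $\gamma$ has a lift $\widetilde\gamma\in H^{q+1}_{p^n}(R')$. By \eqref{eq:bc}, the class $\cores_{R'/R}\widetilde\gamma$ lifts $\alpha$.
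\end{proof}

\begin{corollary}\label{cor:Brauer}
Let $R$ be a ring, let $I$ be an ideal such that $p$ is nilpotent in $R/I$, and let $\alpha\in\Br(R/I)[p^n]$.\par
(1) If $(R,I)$ is a Zariski pair, then $\alpha$ lifts to $\Br(R)[p^n]$.\par
(2) In general, $\alpha$ lifts to $\Br(R[1/f])[p^n]$ for some $f\in1+I$.
\end{corollary}

\begin{proof}
(1) Put $J=I+pR$. The ideal $J/I$ is nilpotent. Hence $(R,J)$ is a Zariski pair, and $\Br(R/I)\to\Br(R/J)$ is bijective. So we may assume $p\in I$. The claim then follows from \eqref{eq:Kummer} and Theorem \ref{thm:main} for $q=1$.\par
(2) The ring $R'=(1+I)^{-1}R$ and the ideal $IR'$ form a Zariski pair with quotient $R/I$. Apply (1), and use that $\Br$ commutes with filtered colimits of rings.
\end{proof}

\begin{remark}
One cannot take $f=1$ in Corollary \ref{cor:Brauer} (2). For the regular domain $R=\Z_{(p)}[x,y]$, the group $\Br(R)$ injects into $\Br(\Q[x,y])=\Br(\Q)$ (\cite[\S7]{AG}). So every class equals its value at the origin, and its reduction modulo $p$ comes from $\Br(\F_p)=0$. On the other hand, the Weyl algebra over $\F_p$ is an Azumaya algebra of degree $p$ over a polynomial ring in two variables, and it is not split because it is a domain.
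\end{remark}

Theorem \ref{thm:main} for $q=1$ extends to twisted coefficients.

\begin{corollary}
Let $(R,I)$ be a Zariski pair with $p\in I$, and let $G$ be a finite $R$-group scheme of multiplicative type killed by a power of $p$. Then $H^2_{\fppf}(R,G)\to H^2_{\fppf}(R/I,G)$ is surjective.
\end{corollary}

\begin{proof}
After decomposing $R$ into a finite product, we may choose a faithfully flat finite \'etale $R$-algebra $S$ such that $G_S$ is a product of groups $\mu_{p^n}$. The trace $\Res_{S/R}G_S\to G$ is \'etale locally a sum map $G^d\to G$ with $d\geq1$. Hence it is surjective, and its kernel $K$ is \'etale locally a product of groups $\mu_{p^n}$. In the notation of the proof of Lemma \ref{lem:poly}, we have $R^j\epsilon_*K=0$ for $j\geq2$. Thus $H^3_{\fppf}(R/I,K)=0$ by \eqref{eq:cd}. It follows that the trace
$$H^2_{\fppf}(S/IS,G)\longrightarrow H^2_{\fppf}(R/I,G)$$
is surjective. It remains to apply Theorem \ref{thm:main} to $(S,IS)$ and to take the trace from $S$ to $R$.
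\end{proof}

\section{The lifting theorem: Semilocal rings}\label{sec:semilocal}

\begin{theorem}\label{thm:semilocal}
Let $R$ be a semilocal ring whose residue fields $k_1,\ldots,k_r$ have positive characteristic. Then $H^{q+1}_m(R)\to\prod_iH^{q+1}_m(k_i)$ is surjective for all $m,q\geq1$. In particular, so is $\Br(R)[m]\to\prod_i\Br(k_i)[m]$.
\end{theorem}

For a field $k$, let $D^{q+1}_m(k)\subset H^{q+1}_m(k)$ be the subgroup generated by the classes $\cores_{L/k}\gamma$, where $L/k$ is a finite separable extension and $\gamma$ is a cyclic class over $L$. By \eqref{eq:bc} and \eqref{eq:add}, these subgroups are preserved by arbitrary field extensions.

\begin{lemma}\label{lem:Dlifts}
Let $R$ be any semilocal ring, with residue fields $k_1,\ldots,k_r$. Then the image of $H^{q+1}_m(R)$ in $\prod_iH^{q+1}_m(k_i)$ contains $\prod_iD^{q+1}_m(k_i)$.
\end{lemma}

\begin{proof}
Let $I$ be the Jacobson radical of $R$. Let $L$ be a finite separable extension of one of the $k_i$, regarded as a finite \'etale $R/I$-algebra, and let $\gamma$ be a cyclic class over $L$. It suffices to lift $\cores_{L/(R/I)}\gamma$.

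By Lemma \ref{lem:semilocal}, there is a finite \'etale $R$-algebra $R'$ with $R'/IR'\cong L\times A'$. This quotient is a finite product of fields, so $R'$ is semilocal with Jacobson radical $IR'$. The class $(\gamma,0)$ over $L\times A'$ is cyclic; extend the character by $0$ and the units by $1$. By Lemma \ref{lem:semilocal} for $R'$ and Theorem \ref{thm:cyclic}, it has a lift $\widetilde\gamma\in H^{q+1}_m(R')$. Then $\cores_{R'/R}\widetilde\gamma$ is the required lift, by \eqref{eq:bc} and \eqref{eq:add}.
\end{proof}

\begin{lemma}\label{lem:coflasque}
Let $k$ be a field, let $\ell$ be a prime invertible in $k$, and put $m=\ell^n$. If $G=\Gal(k(\mu_m)/k)$ is cyclic, then $D^{q+1}_m(k)=H^{q+1}_m(k)$.
\end{lemma}

\begin{proof}
Put $M=\Hom(\mu_m,\Z/m)$. Consider the exact sequence of $G$-modules
\begin{equation}\label{eq:resolution}
0\longrightarrow C\longrightarrow P=\bigoplus_{U\subset G}\ \bigoplus_{\lambda\in M^U}\Z[G/U]\longrightarrow M\longrightarrow0,
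\end{equation}
where $U$ runs over the subgroups of $G$, and the trivial coset in the summand indexed by $(U,\lambda)$ is sent to $\lambda$. For every $U$, the map $P^U\to M^U$ is surjective and $H^1(U,P)=0$. Hence $H^1(U,C)=0$. By a theorem of S.~Endo and T.~Miyata, a lattice with this property over a cyclic group is a direct summand of a permutation lattice (\cite{EM}, or the dual of \cite[Proposition 2]{CTS77}).

Let $\mathcal Z$ be the \'etale motivic complex $\Z_{(\ell)}(q+1)$ on $\Spec k$. We use three facts about it, where $L$ is any finite separable extension of $k$.\par
(i) $\mathcal Z\otimes^L\Z/m\cong\mu_m^{\otimes(q+1)}$ (\cite[Theorem 10.2]{MVW}).\par
(ii) $H^{q+2}_{\et}(L,\mathcal Z)=0$.\par
(iii) $H^{q+1}_{\et}(L,\mu_m^{\otimes(q+1)})$ is generated by cup products of Kummer classes.\par
\noindent
Facts (ii) and (iii) are Hilbert's Theorem 90 in weight $q+1$ and the norm residue theorem (\cite{MS} for $q=1$; \cite{Vo03b} and \cite[\S6]{Vo11} in general).

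By (i), we have $M\otimes^L\mathcal Z\cong\mu_m^{\otimes q}$. By (ii) and Shapiro's lemma, we have $H^{q+2}_{\et}(k,C\otimes\mathcal Z)=0$. So \eqref{eq:resolution} yields a surjection
$$\bigoplus_{(U,\lambda)}H^{q+1}_{\et}(L_U,\mathcal Z)\longrightarrow H^{q+1}_{\et}(k,\mu_m^{\otimes q})=H^{q+1}_m(k),\qquad L_U=k(\mu_m)^U.$$
On the summand $(U,\lambda)$ it is given by $x\mapsto\cores_{L_U/k}(\lambda\cup\overline x)$, where $\overline x$ is the reduction of $x$ modulo $m$. By (iii), $\overline x$ is a sum of classes $(a)\cup(b_1)\cup\cdots\cup(b_q)$. Since $\lambda\cup(a)\in H^1_{\et}(L_U,\Z/m)$, the class $\lambda\cup\overline x$ is a sum of cyclic classes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:semilocal}]
We may assume that $m$ is a power of a prime $\ell$. By Lemma \ref{lem:Dlifts}, it suffices to show $D^{q+1}_m(k)=H^{q+1}_m(k)$ for a field $k$ of characteristic $p>0$. For $\ell=p$ this follows from Proposition \ref{prop:generation}. For $\ell\neq p$, the group $\Gal(k(\mu_m)/k)$ embeds into the cyclic group $\Gal(\F_p(\mu_m)/\F_p)$, and Lemma \ref{lem:coflasque} applies.
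\end{proof}

In characteristic $0$, the group $\Gal(k(\mu_{2^n})/k)$ need not be cyclic, and we do not know whether $D^2_{2^n}(k)=\Br(k)[2^n]$ always holds. The following proposition shows that this is exactly what remains of the question of Auslander and Goldman.

\begin{proposition}\label{prop:criterion}
Let $k$ be a field of characteristic $0$, and let $\alpha\in\Br(k)[m]$. Then $\alpha$ lifts to $\Br(R)[m]$ for every local ring $R$ with residue field $k$ if and only if $\alpha\in D^2_m(k)$.
\end{proposition}

\begin{lemma}\label{lem:rational}
(1) For $K=\Q(x_1,\ldots,x_N)$, we have $D^2_m(K)=\Br(K)[m]$.\par
(2) Let $R$ be a regular local $\Q$-algebra with fraction field $K$ and residue field $\kappa$, and let $\alpha\in\Br(R)[m]$. If $\alpha_K\in D^2_m(K)$, then $\alpha_\kappa\in D^2_m(\kappa)$.
\end{lemma}

\begin{proof}
(1) For $N=0$, every central division algebra over $\Q$ is cyclic of degree equal to its exponent. Let $F$ be a field of characteristic $0$. By Faddeev's exact sequence (\cite[\S6.4, \S6.9]{GS}), a class in $\Br(F(x))[m]$ comes from $\Br(F)[m]$ if its residues at all closed points of $\mathbb A^1_F$ vanish. Let $L=F(y)$ be the residue field of a closed point, where $y$ is the image of $x$, and let $\chi\in H^1_{\et}(L,\Z/m)$. Then $\cores_{L(x)/F(x)}(\chi,x-y)$ has residue $\pm\chi$ at this point, and no other residue on $\mathbb A^1_F$. The claim follows by induction on $N$.\par
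(2) Dividing successively by the members of a regular system of parameters, we may assume that $R$ is a discrete valuation ring. We may then complete it, so that $R=\kappa[[\pi]]$. By \cite{Az}, $\alpha$ is the scalar extension of $\alpha_\kappa$. Put $K'=\bigcup_j\kappa((\pi^{1/j}))$. The finite extensions of $K'$ are the fields $L'=K'\otimes_\kappa L$ with $L/\kappa$ finite, and $L^\times/m\to L'^\times/m$ is bijective. Hence $\Br(\kappa)[m]\to\Br(K')[m]$ is bijective and identifies $D^2_m(\kappa)$ with $D^2_m(K')$. The latter group contains $\alpha_{K'}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:criterion}]
The condition is sufficient by Lemma \ref{lem:Dlifts}. Conversely, let $R$ be the localization of the polynomial ring $\Q[x_a;a\in k]$ at the kernel of the surjection $x_a\mapsto a$ onto $k$. A lift of $\alpha$ to $\Br(R)[m]$ comes from a class $\alpha_0\in\Br(R_0)[m]$, where $R_0\to R$ is a local homomorphism from a local ring of a finitely generated polynomial $\Q$-algebra. Let $k_0\subset k$ be the residue field of $R_0$. By Lemma \ref{lem:rational}, we have $(\alpha_0)_{k_0}\in D^2_m(k_0)$. Hence $\alpha\in D^2_m(k)$.
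\end{proof}

\section{Torsion prime to $p$}\label{sec:counter}
We show that Corollary \ref{cor:Brauer} and Theorem \ref{thm:semilocal} have no common generalization.

\begin{proposition}\label{prop:counter}
Let $\ell$ and $p$ be distinct primes. Then there exist a Zariski pair $(R,I)$ of $\F_p$-algebras and a class in $\Br(R/I)[\ell]$ which is not in the image of $\Br(R)$.
\end{proposition}

Put $k=\overline{\F}_p$, and fix a compatible system of primitive $\ell$-power roots of unity in $k$. For a smooth $k$-variety $X$, write $H^{i,j}(X)$ for motivic cohomology with coefficients in $\Z/\ell$. We have $H^{2j,j}(X)=\CH^j(X)/\ell$. We use the Bockstein $\beta$, a graded derivation of bidegree $(1,0)$, and the reduced power operation $P^1$, of bidegree $(2\ell-2,\ell-1)$. For $u\in H^{1,1}(X)$ and $c\in H^{2,1}(X)$, they satisfy the following formulae (\cite[\S8, \S9]{Vo03a}).
\begin{equation}\label{eq:Steenrod}
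\beta c=0,\qquad P^1u=0,\qquad P^1c=c^\ell,\qquad P^1(cu)=c^\ell u
\end{equation}
For $\ell=2$, the additional term in the Cartan formula vanishes because $\beta c=0$.

By the Beilinson--Lichtenbaum theorem (\cite{Vo03b}, \cite{Vo11}), the motivic cohomology group $H^2(X,\Z/\ell^n(2))$ is $H^2_{\et}(X,\mu_{\ell^n}^{\otimes2})$. Our roots of unity identify the latter with $H^2_{\et}(X,\mu_{\ell^n})$. For affine $X$, we write $[z]\in\Br(X)[\ell]$ for the class thus attached to $z\in H^{2,2}(X)$.

\begin{lemma}\label{lem:theta}
There is a homomorphism $\theta\colon\Br(X)[\ell^\infty]\to\CH^{\ell+1}(X)/\ell$, functorial in the smooth affine $k$-variety $X$, such that $\theta([z])=\beta P^1\beta z$ for $z\in H^{2,2}(X)$.
\end{lemma}

\begin{proof}
Consider the composition
$$H^2(X,\Q_\ell/\Z_\ell(2))\longrightarrow H^3(X,\Z_{(\ell)}(2))\longrightarrow H^{3,2}(X)\xrightarrow{\;\beta P^1\;}\CH^{\ell+1}(X)/\ell,$$
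whose first two arrows are the boundary map and the reduction modulo $\ell$. On the image of $H^{2,2}(X)$ it is $\beta P^1\beta$. By the Kummer sequence, $\Br(X)[\ell^\infty]$ is the quotient of the source by the divisible group $\Pic(X)\otimes\Q_\ell/\Z_\ell$. Since the target is killed by $\ell$, the composition factors through this quotient.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:counter}]
Put $L=(\mathbb A^{\ell+1}_k\setminus\{0\})/\mu_\ell$. It is the complement of the zero section in the line bundle $\mathcal O(-\ell)$ on $\mathbb P^\ell_k$. Let $u\in H^{1,1}(L)=H^1_{\et}(L,\mu_\ell)$ be the class of the quotient map. Then $c=\beta u$ is the pullback of the hyperplane class up to sign.

By J.-P.~Jouanolou's device \cite{Jo}, there is a smooth affine variety $Y$ which is a torsor under a vector bundle on $L\times L$. Let $u_i$ and $c_i$ $(i=1,2)$ be the pullbacks to $Y$ of $u$ and $c$ from the two factors. The first Chern class of $\mathcal O(-\ell)$ is divisible by $\ell$. So the localization sequence and homotopy invariance give
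$$\CH^*(Y)/\ell=\F_\ell[c_1,c_2]/(c_1^{\ell+1},c_2^{\ell+1}).$$
Put $\alpha=[u_1u_2]\in\Br(Y)[\ell]$. By Lemma \ref{lem:theta} and \eqref{eq:Steenrod}, we obtain
$$\theta(\alpha)=\beta P^1(c_1u_2-u_1c_2)=\beta(c_1^\ell u_2-u_1c_2^\ell)=c_1^\ell c_2-c_1c_2^\ell\neq0.$$

Write $Y=\Spec(P/J)$ with $P=k[x_1,\ldots,x_N]$, and put $R=(1+J)^{-1}P$ and $I=JR$. Then $(R,I)$ is a Zariski pair with $R/I=P/J$. Suppose that $\alpha$ lifts to $\Br(R)$. Then it is the restriction of a class $\widetilde\alpha\in\Br(U)$ for an affine open neighborhood $U$ of $Y$ in $\mathbb A^N_k$. We may replace $\widetilde\alpha$ by its $\ell$-primary component. Since $U$ is open in an affine space, we have $\CH^{\ell+1}(U)=0$. Hence $\theta(\widetilde\alpha)=0$, and so $\theta(\alpha)=0$ by functoriality. This is a contradiction.
\end{proof}

\end{document}
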